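\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[A quadratic bound for surfaces with vector fields.]{A quadratic bound for smooth canonically polarized surfaces with vector fields in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth canonically polarized surface $X$ in characteristic $p>0$ has a smooth automorphism scheme as soon as $p\geq 22\sqrt{K_X^2}$ or $p>6K_X^2+3$. The square root is the true order of growth: for every $p\geq 5$ there is such a surface with $K_X^2=2p^2-8$ and a nontrivial $\mu_p$ action. We also construct, in every odd characteristic, a smooth canonically polarized surface which has a nonzero global vector field and is not uniruled.
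\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface with ample canonical class over an algebraically closed field $k$. The group scheme $\Aut(X)$ is finite, with Lie algebra $H^0(X,T_X)$. In characteristic zero this Lie algebra vanishes, which is why the moduli stack of such surfaces is Deligne--Mumford. In characteristic $p>0$ it may be nonzero~\cite{La83},~\cite{SB96}. A boundedness argument shows that, for fixed numerical invariants, this happens for only finitely many $p$~\cite[Theorem 3.1]{Tz15}. This leads to the following problem, raised in~\cite{Tz15}.

\begin{problem}
Suppose that $\Aut(X)$ is not smooth. How large can $p$ be in terms of $K_X^2$?
\end{problem}

The main theorem of Tziolas' paper~\cite{Tz15} concerns $K_X^2\leq 2$. It shows that, with some exceptions in characteristics $3$, $5$ and $7$, a surface with a nonzero vector field is uniruled, and that it is unirational and simply connected if $K_X^2=1$. In~\cite{Tz20a} Tziolas obtained unirationality and simple connectedness for any $v=K_X^2$, provided that $p>\max\{8v^3+12v^2+3,\,4508v+3\}$. These results restrict $X$ but do not exclude vector fields. In~\cite{Tz20b} he excluded $\mu_p$ actions when $\ln p>9!\,e^{7v}$. The last two papers allow rational double points. The structure of the Lie algebra $H^0(X,T_X)$ is studied by Schr\"oer and Tziolas in~\cite{ST21},~\cite{ST26}.

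We solve the problem up to a constant factor.

\begin{theorem}\label{main}
Let $X$ be a smooth canonically polarized surface over an algebraically closed field of characteristic $p>0$. Suppose that $\Aut(X)$ is not smooth, that is, $H^0(X,T_X)\neq 0$. Then
\[
p<22\sqrt{K_X^2}\qquad\text{and}\qquad p\leq 6K_X^2+3 .
\]
If $\Aut(X)$ contains $\alpha_p$, then moreover $p(p-3)\leq 90K_X^2$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $k$ be an algebraically closed field of characteristic $p\geq 3$.
\begin{enumerate}
\item There is a smooth canonically polarized surface $X$ over $k$ with a nontrivial $\mu_p$ action and $K_X^2=6p^2-12$, which is not uniruled and has infinite \'etale fundamental group.
\item If $p\geq 5$, there is a smooth canonically polarized surface $X$ over $k$ with a nontrivial $\mu_p$ action and $K_X^2=2p^2-8$.
\end{enumerate}
\end{theorem}

The first part answers the question, asked in the last section of~\cite{Tz15}, whether non uniruled examples exist for $p>2$. It also shows that uniruledness and simple connectedness already fail when $K_X^2$ is of order $p^2$. The two theorems have the following immediate consequences.

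\begin{corollary}
For $p\geq 5$, the least value $\kappa(p)$ of $K_X^2$ for a smooth canonically polarized surface in characteristic $p$ with non smooth automorphism scheme satisfies
\[
p^2/484<\kappa(p)\leq 2p^2-8.
\]
\end{corollary}

\begin{corollary}
The moduli stack of smooth canonically polarized surfaces with $K^2=v$ in characteristic $p$ is Deligne--Mumford if $p\geq 22\sqrt v$ or $p>6v+3$. In particular this holds for $v=1$, $p\geq 11$, which covers Godeaux surfaces, and for $v=2$, $p\geq 17$.
\end{corollary}

Thus in these characteristics the surfaces described by the main theorem of~\cite{Tz15} do not exist. We do not determine the best constant in Theorem~\ref{main}, nor whether examples with $K_X^2\leq 2$ exist in the remaining characteristics. The proof uses the smoothness of $X$ in an essential way.

The proof starts, as in~\cite{RS76} and~\cite{Tz15}, from the quotient of $X$ by a $p$-closed vector field $D$. A pencil of curves tangent to $D$ has arithmetic genus at least $(p-1)/2$. This is a form of Tate's theorem on genus change~\cite{Ta52}, which is exploited in Tziolas' papers, and it accounts for one factor $p$. The second factor has a different source. Ekedahl's vanishing theorem allows us to construct a canonical vector field $D_1$ on the quotient, in the spirit of the foliations of higher height of~\cite{Ek87}. A pencil tangent to both $D$ and $D_1$ has genus at least of order $p^2$. It then remains to find such a pencil in a bounded multiple of $K_X$.

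Section~\ref{prelim} fixes notation and states the results that we quote. Section~\ref{quotient} constructs $D_1$, and Section~\ref{pencils} proves the genus bounds. Vector fields of additive and multiplicative type are treated in Sections~\ref{additive} and~\ref{multiplicative}. Theorem~\ref{main} follows from Theorems~\ref{add-thm} and~\ref{mult-thm}. Theorem~\ref{sharp} is proved in Section~\ref{examples}.

\section{Preliminaries.}\label{prelim}

Theorem~\ref{main} is trivial for $p\leq 7$. Until the end of Section~\ref{multiplicative} we therefore assume that $p\geq 11$, and that $X$ is a smooth canonically polarized surface with $H^0(X,T_X)\neq0$. Put $K=K_X$, $\chi=\chi(\cO_X)$ and $F=k(X)$. For a divisor $H$ put
\[
\gamma(H)=H^2+K\cdot H,
\]
so that $\gamma(C)=2p_a(C)-2$ for an integral curve $C$. We often use the Hodge index inequality $H^2\leq (K\cdot H)^2/K^2$. The polar divisor of $f\in F$ is denoted by $(f)_\infty$; it is nef. We quote three results.

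\begin{theorem}[{\cite[Theorem II.1.7]{Ek88}, \cite{SB91}}]\label{vanishing}
We have $H^1(X,-mK)=0$ for $m\geq 1$, and $\chi\geq 1$. Hence, for $m\geq2$, $H^1(X,mK)=0$ and $h^0(mK)=\chi+\binom m2K^2$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CFHR}}]\label{cfhr}
Let $E$ be an effective divisor on a smooth projective surface, $Z\subset E$ a finite subscheme and $H$ a divisor. If $H\cdot B>2p_a(B)-2+\deg(Z\cap B)$ for all $0<B\leq E$, then $H^0(\cO_E(H))\to H^0(\cO_Z(H))$ is surjective.
\end{theorem}

\begin{theorem}[{Alexeev~\cite{Al94}, see~\cite[Theorem 2]{HK16}}]\label{alexeev}
There is $v_0>0$ such that $\operatorname{vol}(K_Y+B)\geq v_0$ for every projective log canonical surface $(Y,B)$ over $k$ with $B$ reduced and $K_Y+B$ big.
\end{theorem}

The references treat the ample case, to which one reduces by passing to the log canonical model~\cite{Tan14}. This theorem only serves to show that an induction stops, and $v_0$ does not enter our constants.

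By~\cite[Proposition 4.1]{Tz15} there is a nonzero global vector field $D$ with $D^p=\lambda D$, $\lambda\in\{0,1\}$. It is of \emph{additive type} if $\lambda=0$ and of \emph{multiplicative type} if $\lambda=1$. Let $F_1=\ker D\subset F$ and let $\pi\colon X\to Y_1$ be the quotient. The surface $Y_1$ is normal and homeomorphic to $X$, with structure sheaf $\cO_1=\cO_X\cap F_1$. Let $\Delta$ be the divisorial part of the zero scheme of $D$. The following facts are in~\cite{RS76}.
\begin{itemize}
\item Outside a finite set, which contains only zeros of $D$, there are formal coordinates $x,y$ with $\hat\cO_1=k[[x^p,y]]$ and $D$ a multiple of $\partial/\partial x$.
\item $K=\pi^*K_{Y_1}+(p-1)\Delta$.
\item If $\lambda=1$, then locally $D=ax\,\partial/\partial x+by\,\partial/\partial y$ with $a,b\in\Fp$. In particular $\Delta$ is smooth and disjoint from the isolated zeros of $D$.
\end{itemize}
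An integral curve $C\not\subset\Delta$ is called \emph{invariant} if $D(I_C)\subset I_C$. Then $C=\pi^*\pi(C)$, and $D$ induces a nonzero rational vector field on the normalization of $C$.

Let $L\subset\Omega_X$ be the invertible sheaf of $1$-forms that kill $D$. Contraction with $D$ identifies rational $2$-forms with rational sections of $L$, and gives $L=K+\Delta$. Put $N=L^{-1}$. Its rational sections are the rational vector fields modulo $D$. The field $D$ acts on $H^0(mK)\subset H^0(mL)$ by Lie derivative, and the relation $D^p=\lambda D$ persists. If a function or a section is an eigenvector of $D$, then every component $C\not\subset\Delta$ of its divisor with multiplicity prime to $p$ is invariant. Fix $f\in F_1\setminus F^p$. The rational sections of $mL$ killed by $D$ are the $g\,(df)^m$ with $g\in F_1$. A superscript $D$ denotes the kernel of $D$, and we put
\[
W_m=H^0(X,mL)^D .
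\]

\section{A vector field on the quotient.}\label{quotient}

In this section we show that $D$ is the first member of a canonical pair of vector fields.

\begin{proposition}\label{D1}
There is a unique derivation $D_1\colon \cO_1\to\cO_X(\Delta)$ such that $D_1(f^p)=(Df)^p$ for all $f\in F$. It has the following properties.
\begin{enumerate}
\item $D_1(F_1)\subset F_1$ and $D_1^p=\lambda D_1$.
\item The rule $D_1(df)=d(D_1f)$ extends $D_1$ to a derivation of the graded ring $\bigoplus_m W_m$, again with $D_1^p=\lambda D_1$.
\item If $\lambda=1$, then $D_1$ preserves $\cO_1$ and each $H^0(mK)^D$.
\end{enumerate}
\end{proposition}

\begin{proof}
A derivation $F_1\to F$ that kills $F^p$ is the restriction of a rational vector field, unique modulo $D$. It is therefore a rational section of $N$. At a general point of any curve, $\hat\cO_1=k[[x^p,y]]$ and $\partial/\partial y$ generates $N$. So such a derivation maps $\cO_1$ to $\cO_X(E)$ exactly when it is a section of $N(E)$. Since $N(\Delta)=\cO_X(-K)$ has no global sections, uniqueness follows.

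Let $U\subset X$ be affine and open. As $U$ is smooth, the ring homomorphism
\[
\exp(\epsilon D)=\sum_{i<p}\epsilon^iD^i/i!\colon\ \cO(U)\longrightarrow \cO(U)[\epsilon]/(\epsilon^p)
\]
lifts to a $k$-algebra homomorphism $e_U\colon\cO(U)\to\cO(U)[\epsilon]/(\epsilon^{p+1})$. For $g\in\cO_1(U)$ write $e_U(g)=g+\epsilon^p\delta_U(g)$. Then $\delta_U\colon\cO_1(U)\to\cO(U)$ is a derivation, and $e_U(f^p)=e_U(f)^p$ gives $\delta_U(f^p)=(Df)^p$. The differences $\delta_U-\delta_V$ form a cocycle in $N\subset N(\Delta)$. By Theorem~\ref{vanishing}, $H^1(N(\Delta))=0$. Hence there are sections $n_U$ of $N(\Delta)$ such that the derivations
\begin{equation}\label{glue}
D_1=\delta_U+n_U
\end{equation}
glue. Since $D$ preserves $\cO_X(\Delta)$ and kills $\cO_1$, the composition $DD_1$ is a derivation $\cO_1\to\cO_X(\Delta)$. It kills $F^p$, so it is zero. Thus $D_1(F_1)\subset F_1$.

Viewed as rational sections of $N$, the $n_U$ have a common polar divisor $A\leq\Delta$. On each component $C$ of $A$, their leading terms glue to a nonzero section of $N(A)|_C$. Therefore
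\begin{equation}\label{poles}
(L-A)\cdot C\leq 0 .
\end{equation}
Let $R$ be the part of $\Delta-A$ supported on $A$. Then $R\cdot C\leq(\Delta-A)\cdot C\leq -K\cdot C<0$ for every component $C$ of $A$. So the intersection matrix of these components is negative definite. If $\lambda=1$, then $\Delta$ is reduced and $R=0$, which forces $A=0$.

\textbf{Claim.} For $m\geq0$, a section $s\neq0$ of $mL$ over $X\setminus A$ is regular on $X$.

Write $\dv(s)-mA=E_0+E_1$, where $E_1$ is supported on $A$ and $E_0\geq0$ has no component in $A$. By~(\ref{poles}), $E_1\cdot C\leq0$ for all components $C$ of $A$. Negative definiteness gives $E_1\geq0$, and the claim follows.

The derivation $\xi=D_1^p-\lambda D_1$ kills $F^p$, so it is a section of $N$ over $X\setminus A$. By the claim, $s\xi^2$ is constant for every $s\in H^0(2L)$. Since $h^0(2L)\geq2$, we get $\xi=0$. This proves (1).

As $D_1$ preserves $F^p$, it acts by Lie derivative on $\Omega_{F_1/F^p}=F_1\,df$, and hence on all the sections $g(df)^m$. The identity $D_1^p=\lambda D_1$ holds on $g$ and on $df$, and so everywhere. Off $A$, the derivation $D_1$ preserves $\cO_1$. Hence it preserves the regularity of $g(dy)^m$ at the general point of any curve not in $A$, and (2) follows from the claim.

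Finally let $\lambda=1$. Locally $\Delta=\{x=0\}$ with $Dx=ax$, so $D_1(x^p)=ax^p$. Thus $D_1$ does not lower the order of $g(dy)^m$ along $\Delta$. Since $K=L-\Delta$, this proves (3).
\end{proof}

We write $F_2=\ker D_1\subset F_1$.

\section{Invariant curves and pencils.}\label{pencils}

We now show that functions in $F_1$ and in $F_2$ have large degree.

\begin{lemma}\label{local}
Let $C$ be an invariant curve, $P\in C$ a point, and $\partial$ the rational vector field induced by $D$ on the normalization $\tilde C$.
\begin{enumerate}
\item If $D(P)=0$ and $\operatorname{mult}_PC<p$, then $\partial$ vanishes at all points over $P$.
\item If $D(P)\neq0$ and $C$ is singular at $P$, then $p_a(C)\geq(p-1)/2$. If in addition some element of $F_2$ has order one along $C$, then $p_a(C)\geq(p^2-1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a branch at $P$, of multiplicity $e<p$, and $x\in\mathfrak m_P$ of order $e$ on it. Since $Dx\in\mathfrak m_P$, we have $\ord\partial+e-1=\ord(Dx)\geq e$.

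(2) In suitable coordinates $C$ has an equation in $k[[x^q,y]]$ with $q=p$. Under the extra assumption we can take $q=p^2$. Indeed, $D_1$ is regular at the smooth point $\pi(P)$, and $D_1(x^p)=(Dx)^p$ is a unit. So $Y_1/D_1$ is smooth at the image of $P$, with complete local ring $k[[x^{p^2},y]]$ for a suitable $y$. The assumption says that $C$ is the pullback of its image in $Y_1/D_1$.

As $C$ is singular, its equation lies in $(y^2,x^q)\subset(y,x^r)^2$, where $r=(q-1)/2$. Let $m_1,\dots,m_r$ be the multiplicities of $C$ at the first $r$ infinitely near points on $\{y=0\}$. Then $\sum m_i\geq 2r$, and so $p_a(C)\geq\sum\binom{m_i}{2}\geq\sum(m_i-1)\geq r$.
\end{proof}

\begin{proposition}\label{pencil}
Let $X\dashrightarrow B$ be a dominant rational map to a smooth projective curve, and let $H$ be the pullback of a general point.
\begin{enumerate}
\item If $k(B)\subset F_1$, then $\gamma(H)\geq p-3$.
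\item If $k(B)\subset F_2$, then $\gamma(H)\geq p(p-3)$.
\end{enumerate}
In particular $\gamma((f)_\infty)\geq p(p-3)$ for every nonconstant $f\in F_2$.
\end{proposition}

\begin{proof}
\textbf{Case 1.} Suppose that $k(B)$ is algebraically closed in $F$. Resolve the map to a fibration $\phi\colon X'\to B$. Its general fiber $C'$ is integral, and the image $C=H$ of $C'$ in $X$ is invariant. Assume that the inequality in question fails, so that $p_a(C)<(p-1)/2$ in (1) and $p_a(C)<(p-1)(p-2)/2$ in (2). In both cases all multiplicities of $C$ are at most $p-2$. By Lemma~\ref{local}, $C$ is smooth away from the zeros of $D$, and $\partial$ is regular on $\tilde C$. So $\tilde C$ has genus at most one, and the zero divisor of $\partial$ has degree at most $2$.

Since $X$ is of general type, $C'$ must be singular. Hence $d\phi$ vanishes along a horizontal curve $\Gamma'\subset X'$. The map $\Gamma'\to B$ is then inseparable, so $C'$ meets $\Gamma'$ at singular points of $C'$, with local intersection numbers at least $p$. If $\Gamma'$ were contracted to a point of $X$, then $C$ would have multiplicity at least $p$ there. So the image $\Gamma$ of $\Gamma'$ is a curve. Its general point $P$ is a singular point of a general $C$, and hence a zero of $D$. Thus near $P$ we have $D=hD'$, where $D'$ is regular and $h$ is an equation of $\Gamma$.

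On a branch of $C$ at $P$ of multiplicity $e$, apply $D$ to a function of order $e$. This gives $\ord\partial\geq\ord h-e+1$. Summing over the branches, $\partial$ has at least $p-(p-2)+1=3$ zeros, a contradiction.

\textbf{Case 2.} In general, let $k(B')$ be the algebraic closure of $k(B)$ in $F$, let $d=[k(B'):k(B)]$, and let $C$ be the general fiber over $B'$. Then $H\equiv dC$ and $C$ is nef, so $\gamma(H)\geq d\gamma(C)\geq d$. A nonzero derivation of $k(B')$ with values in $F$ has kernel $k(B')^p$.

If $k(B')\not\subset F_1$, then $k(B)\subset k(B')^p$, and so $d\geq p$. In (2) the formula $D_1(f^p)=(Df)^p$ even gives $k(B)\subset k(B')^{p^2}$, and so $d\geq p^2$. If $k(B')\subset F_1$, then $\gamma(C)\geq p-3$ by Case 1, which proves (1). For (2), either $k(B')\subset F_2$ and Case 1 applies, or $k(B)\subset k(B')^p$ and $d\geq p$.
\end{proof}

\begin{corollary}\label{two-sections}
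If $H^0(mK)^D$ contains two linearly independent eigenvectors of $D_1$ with the same eigenvalue, then $p(p-3)\leq m(m+1)K^2$.
\end{corollary}

\begin{proof}
Their ratio lies in $F_2$. Its polar divisor $H$ is nef and is contained in a member of $|mK|$, so $\gamma(H)\leq m(m+1)K^2$.
\end{proof}

\section{Surfaces with vector fields of additive type.}\label{additive}

The result of this section is the following.

\begin{theorem}\label{add-thm}
If $D^p=0$, then $K^2\geq2$ and $p(p-3)\leq90K^2$.
\end{theorem}

For $p\geq11$ these inequalities imply both $p\leq 6K^2+3$ and $p<22\sqrt{K^2}$. We argue by contradiction, and assume throughout this section that $D^p=0$ and that
\[
K^2=1\quad\text{or}\quad p(p-3)>90K^2 .
\]
In either case $p^2>90K^2$.

\begin{lemma}\label{small-delta}
We have $2K\cdot\Delta\leq K^2$. In particular $\Delta=0$ if $K^2=1$.
\end{lemma}

\begin{proof}
Suppose not, and put $\tau=(p-1)(K\cdot\Delta)/K^2-1$. Let $Y'$ be a resolution of $Y_1$. Let $M$ be the pullback to $Y'$ of the ample $\mathbb{Q}$-divisor on $Y_1$ whose pullback to $X$ is $K$. The formula for $\pi^*K_{Y_1}$ gives $K_{Y'}\cdot M=-\tau M^2$. So $K_{Y'}+\tau'M$ is not pseudoeffective for $0<\tau'<\tau$. Run the minimal model program for this divisor. As $M$ is nef, only $(-1)$-curves are contracted, and the program ends with a ruled surface or with $\mathbb{P}^2$. A general fiber, respectively a general line, $\Gamma$ satisfies $M\cdot\Gamma<2/\tau'$, respectively $M\cdot\Gamma<3/\tau'$.

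Let $H$ be the pullback of $\Gamma$ to $X$, and let $d=K\cdot H=pM\cdot\Gamma$. Since $d$ is an integer, taking $\tau'$ close to $\tau$ gives one of the following:
\begin{enumerate}
\item $d\leq 2p/\tau$, and $\gamma(H)\geq p-3$ by Proposition~\ref{pencil};
\item $d\leq 3p/\tau$, and $H^2\geq p$ because $X\dashrightarrow\mathbb{P}^2$ has degree $p$.
\end{enumerate}
If $K^2\leq2$, then $K\cdot\Delta\geq K^2$ and $\tau\geq p-2$. In (1) we get $d\leq2$ and $\gamma(H)\leq6$. In (2) we get $d\leq3$ and $H^2\leq9$. If $K^2\geq3$, then $p\geq19$ and $\tau>(p-3)/2$. In (1) we get $d\leq4$ and $\gamma(H)\leq 4+16/3$. In (2) we get $d\leq7$ and $H^2\leq49/3$. Each case is contradictory.
\end{proof}

\begin{lemma}\label{integrate}
Let $\delta$ be a $k$-derivation of a field with $\delta^p=0$, and let $\delta z=1$. Let $U$ be a finite dimensional $\delta$-stable subspace that contains $1,z,\dots,z^j$ but not $z^{j+1}$. If the kernel of $\delta$ on $U+kz^{j+1}$ is $k$, then $U=\langle1,z,\dots,z^j\rangle$.
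\end{lemma}

\begin{proof}
The space $U$ is a single Jordan block for $\delta$, so every proper stable subspace lies in $\delta(U)$. If $U\neq\langle1,\dots,z^j\rangle$, there is $f\in U$ with $\delta f=(j+1)z^j$. Then $f-z^{j+1}\in k$, and so $z^{j+1}\in U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{add-thm}]
Let $H$ be an effective divisor contained in a member of $|6L|$. By Lemma~\ref{small-delta}, $K\cdot H\leq9K^2$, so $\gamma(H)\leq90K^2$. If $K^2=1$, then $L=K$ and $\gamma(H)\leq42$. In both cases $\gamma(H)<p(p-3)$. By Proposition~\ref{pencil}, the kernel of $D_1$ on $W_6$ therefore has dimension at most one.

Since $D$ and $D_1$ are nilpotent, there are nonzero $\sigma_2\in W_2$ and $\sigma_3\in W_3$ killed by $D_1$. Then $\sigma_2^3$ and $\sigma_3^2$ are proportional. So the square of $\sigma=\sigma_3/\sigma_2$ is regular, which means that $\sigma\in W_1$. Let $S\in|L|$ be the divisor of $\sigma$, and put
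\[
V_m=W_m/\sigma^m=\{f\in F_1:\ (f)_\infty\leq mS\}.
\]
These spaces are $D_1$-stable. The kernel of $D_1$ on $V_6$ is $k$, so $V_6$ is a single Jordan block.

\textbf{Claim 1.} $V_4\neq k$.

Suppose that $V_4=k$. Then $W_2=k\sigma^2$. As $H^0(2K)^D\neq0$, the section $\sigma$ is a regular $2$-form; let $S_0=S-\Delta\in|K|$ be its divisor as such. The spaces
\[
U_m=H^0(mK)/\sigma^m=\{f\in F:\ (f)_\infty\leq mS_0\}
\]
are $D$-stable, and the kernel of $D$ on $U_4$ is $k$. Since $\dim U_2\geq2$, there is $z\in U_2$ with $Dz=1$. Put $G=(z)_\infty$, and let $j_m$ be the largest integer with $j_mG\leq mS_0$. By Lemma~\ref{integrate}, $\dim U_m=j_m+1$ whenever $m\leq4$ and $(j_m+1)G\leq4S_0$. This condition holds for $m=2$, and it holds for $m=3$ unless $j_3=2$. Therefore
\[
j_2+1=K^2+\chi,\qquad\text{and}\qquad j_3+1=3K^2+\chi\ \text{ unless } j_3=2 .
\]
If $K\cdot G=1$, then $G^2$ is odd and nonnegative, so $K^2=1$ by the index theorem. Then $G=S_0$ and $j_m=m$, and the two equations give $\chi=2$ and $\chi=1$. Hence $K\cdot G\geq2$. Now $j_2\geq K^2$ and $j_2G\leq 2S_0$ force $(K^2)\,G=2S_0$. So $j_3=\lfloor3K^2/2\rfloor$. This number is different from $2$ and smaller than $3K^2$, a contradiction.

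\textbf{Claim 2.} Let $Q$ be the polar divisor of a general element of $V_4$. Then $Q$ is divisible by $p$, and $Q^2=0$.

For $f\in F_1$ put $\nabla f=df/\sigma\in F_1$. The operator $\nabla$ commutes with $D_1$. It maps $V_4$ to $V_6$, since for $f\in V_4$ the polar divisor of $df$, as a section of $L$, is at most $5S$. As $V_6$ is a single Jordan block, $V_4$ is the kernel of a power of $D_1$ on $V_6$. Hence $\nabla V_4\subset V_4$.

If $f$ has a pole of order $e$ prime to $p$ along a curve, then $\nabla f$ has a pole of order at least $e+1$ there. So $Q=pQ'$ for a nef divisor $Q'$. From $Q\leq4S$ we get $K\cdot Q\leq6K^2$, and so $Q'^2\leq36K^2/p^2<1$. The claim follows.

By Claim 2, the linear system defined by $V_4$ has no base points and maps $X$ onto a curve. So every function in the field generated by $V_4$ has a polar divisor of square zero.

By Claim 1 there is $u\in V_4$ with $D_1u=1$. Let $j$ be the largest integer with $u^j\in V_4$. The polar divisor $H$ of an element of $V_4+ku^{j+1}\subset V_8$ satisfies $\gamma(H)=K\cdot H\leq12K^2<p(p-3)$. So Proposition~\ref{pencil} and Lemma~\ref{integrate} give $V_4=\langle1,u,\dots,u^j\rangle$. Here $j<p$, because $D_1^p=0$.

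Thus $Q=j(u)_\infty$, and therefore $(u)_\infty=pH'$ with $H'^2=0$. Since $\gamma(H')$ is even, $K\cdot H'\geq2$. It follows that
\[
2p\leq K\cdot(u)_\infty\leq K\cdot Q\leq 6K^2 .
\]
Let $n=\dim H^0(4K)^D$. The elements of this space are $\sigma^4$ times polynomials in $u$, and two of these polynomials have degrees that differ by at least $n-1$. Hence $(n-1)(u)_\infty$ is contained in a member of $|4K|$, which gives $2p(n-1)\leq4K^2$. On the other hand, $D$ has $n$ Jordan blocks on $H^0(4K)$, each of length at most $p$. Therefore
\[
6K^2+1\leq h^0(4K)\leq pn\leq p+2K^2\leq5K^2,
\]
which is absurd.
\end{proof}

\section{Surfaces with vector fields of multiplicative type.}\label{multiplicative}

In this section $D^p=D$, and we prove the following.

\begin{theorem}\label{mult-thm}
If $D^p=D$, then $p\leq6K^2+3$ and $p<22\sqrt{K^2}$.
\end{theorem}

The idea is to iterate the construction of Section~\ref{quotient}. The iteration has to stop, and it can only stop at a fixed point of a special kind.

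\begin{proposition}\label{tower}
There are an isolated zero $P$ of $D$, an integer $a$ prime to $p$, and \'etale coordinates $x,y$ centered at $P$ with $Dx=ax$ and $Dy=-ay$, such that one of the following holds.
\begin{enumerate}
\item[(A)] $D_1(xy)$ does not vanish at $P$.
\item[(B)] An \'etale neighborhood $\Spec R$ of $P$ has a $\Z/p^2$-grading with $\deg x=a$ and $\deg y=-a$, such that $D$ is multiplication by $j$ on $R_j$, and $D_1$ is multiplication by $j$ on $R_{pj}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a derivation $\delta$ from a subfield of $F$ to $F$ \emph{logarithmic} if $\delta(g)/g$ never has a pole along $\Delta$. Put $F_0=F$ and $D_0=D$. Let $n\geq1$ and $q=p^n$. Suppose that for $i<n$ we have constructed derivations $D_i$ of $F_i$, with kernels $F_{i+1}$, such that the following hold with $\cO_i=\cO_X\cap F_i$.
\begin{enumerate}
\item[(a$_n$)] For $i<n$, $D_i$ preserves $\cO_i$, is logarithmic, and satisfies $D_i^p=D_i$ and $D_i(f^{p^i})=(Df)^{p^i}$.
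\item[(b$_n$)] $X$ is covered by connected \'etale charts $\Spec R$ with $\Z/q$-gradings. For $i\leq n$, the sum of the $R_j$ with $p^i\mid j$ is the ring of sections of $\cO_i$. For $i<n$, $D_i$ is multiplication by $j$ on $R_{p^ij}$.
\end{enumerate}
The sheaves $\cO_i$ make sense on \'etale charts because purely inseparable morphisms preserve the \'etale site. For $n=1$ the conditions hold, with Zariski charts graded by the eigenspaces of $D$.

\textbf{Step 1: local candidates for $D_n$.} After shrinking a chart, choose homogeneous $x,y\in R$, of degrees $a,b\in\Z$, such that $dx\wedge dy$ has no zeros. Then $R$ is free over the ring $R^q\subset R_0$ of $q$-th powers, with basis $x^iy^j$, $0\leq i,j<q$. Moreover $D=ax\,\partial/\partial x+by\,\partial/\partial y$. We may assume that $p\nmid a$. If the chart meets $\Delta$, then $p\mid b$ and $\Delta=\{x=0\}$.

The ring $\tilde R=\bigoplus_{j\in\Z}R_jT^j$ is generated over $R^q[T^{\pm q}]$ by $xT^a$ and $yT^b$, subject only to the relations giving their $q$-th powers. So it has a derivation $\nabla_0$, which preserves the degree in $T$, with
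\[
\nabla_0(f^q)=(Df)^q,\qquad\nabla_0(T^q)=-T^q,\qquad\nabla_0(xT^a)=\nabla_0(yT^b)=0 .
\]
Each monomial $x^iy^j\in R_0$ is an eigenvector of $\nabla_0$. Hence $\nabla_0$ preserves $R_0\cap xR$, and its restriction to $R_0$ is logarithmic.

\textbf{Step 2: gluing.} The logarithmic derivations $\cO_n\to\cO_X$ that kill $q$-th powers are exactly the sections of $N$. It suffices to check this at the general point of a curve. If the curve is not in $\Delta$, we may assume that $x$ is a unit there, after exchanging $x$ and $y$ if necessary. Let $w=yx^c$ have degree zero. It generates the fraction field of $R_0$ over that of $R^q$. So a derivation killing $q$-th powers has the form $h\,\partial/\partial y$, and $\partial/\partial y$ generates $N$. Off $\Delta$ we have $R_0=R^q[w]$, so the derivation is regular exactly when $h$ is. Along $\Delta$ it sends $w$ to $hw/y$, so it is logarithmic exactly when $h$ is regular.

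Since $\Delta$ is reduced and $K$ is ample, $H^0(\cO_\Delta(-K))=0$. Theorem~\ref{vanishing} then gives $H^1(N)=0$, and also $H^0(N)=0$. So there is a global logarithmic derivation $D_n\colon\cO_n\to\cO_X$ with $D_n(f^q)=(Df)^q$. On each chart $D_n=\nabla_0+\nu$, where $\nu$ is a section of $N$.

Suppose that $D_n(\cO_n)\subset\cO_i$ for some $i<n$. Then $D_iD_n$ is a logarithmic derivation on $\cO_n$ that kills $q$-th powers, so it is zero. By induction $D_n$ preserves $\cO_n$. In the same way $D_n^p-D_n=0$. Thus (a$_{n+1}$) holds. For $n=1$ we recover the derivation of Proposition~\ref{D1}, by its uniqueness.

\textbf{Step 3: refining the gradings.} Suppose that $\nu$ is induced by a regular vector field $\xi$ on the chart. Since $\nu$ preserves $R_0$, we may replace $\xi$ by its component of degree zero. Then $\nabla=\nabla_0+\xi$ is a derivation of $\tilde R$ that extends $D_n$, and $\nabla(T^q)=-T^q$.

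The derivation $\nabla^p-\nabla$ kills $R_0$, and each $R_j$ is a finite torsion free $R_0$-module of rank one. So $\nabla^p-\nabla=h\mathcal{E}$, where $\mathcal{E}$ is multiplication by $j$ on $R_jT^j$, and $h\in R_0$ by normality. Since $\nabla^p-\nabla$ commutes with $\nabla$, we have $D_nh=0$. After an \'etale covering there is $g\in R_0$ with $g^p-g=-h$, and then $D_ng=0$. Replacing $\nabla$ by $\nabla+g\mathcal{E}$, we obtain $\nabla^p=\nabla$. The subspaces
\[
R'_j=\{f\in R_j:\ \nabla(fT^j)=0\}
\]
depend only on $j$ modulo $pq$. They form a $\Z/pq$-grading that refines the given one, because $R'_{j+iq}T^j$ is the $i$-eigenspace of $\nabla$ on $R_jT^j$. Hence (b$_{n+1}$) holds if $\nu$ lifts to $T_X$ near every point.

The image of $T_X\to N$ is $IN$, where $I$ is the reduced ideal of the isolated zeros of $D$. So the lifting can fail only if $\nu$ generates $N$ at an isolated zero $P$. In that case $x$ and $y$ vanish at $P$. With $w=x^by^{-a}$, the form $ax\,dy-by\,dx=-xy\,dw/w$ generates $L$ at $P$. So $xy\,\nu(w)/w$ is a homogeneous element of degree $a+b$ that does not vanish at $P$. This forces $a+b\equiv0\pmod q$. Then $d(xy)$ generates $L$, and $D_n(xy)=\nabla_0(xy)+\nu(xy)$ does not vanish at $P$. If $n=1$ we get (A). If $n\geq2$, reducing the grading modulo $p^2$ gives (B).

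\textbf{Step 4: the process stops.} Suppose that it does not. Let $Y_n$ be the normal surface with structure sheaf $\cO_n$, and let $\Delta_n$ be the reduced image of $\Delta$. The scheme $\Spec R_0$ is \'etale over the toric surface defined by the monomials in $x,y$ of degree zero, and $\Delta_n$ comes from the toric boundary. Hence $(Y_n,\Delta_n)$ is log canonical.

Let $\delta\colon\cO_n\to\cO_X$ be a local logarithmic derivation, and use the notation of Step 2. The elements $x^q,w^q$ form a $p$-basis of the field of $q$-th powers, and $\delta(w^q)=0$. So $\delta$ agrees with $hD_n$ on $q$-th powers, where $h=\delta(x^q)/(ax^q)$ is regular. The sheaf of logarithmic derivations is therefore $N\oplus\cO_XD_n$. In codimension one it is also the pullback of $T_{Y_n}(-\log\Delta_n)$. Taking determinants, we find that $K_{Y_n}+\Delta_n$ pulls back to the big divisor $L$. Its volume is $\operatorname{vol}(L)/p^n$, which contradicts Theorem~\ref{alexeev} for large $n$.
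\end{proof}

Fix $P$, $x$ and $y$ as in the proposition. Let $Z$ be the subscheme of length $4$ at $P$ defined by $(x^2,y^2)$.

\begin{lemma}\label{jets}
The map $H^0(mK)\to H^0(\cO_Z(mK))$ is surjective for $m=7$. It is also surjective for $m=4$, provided that $K^2\geq4$ and no curve $C$ with $K\cdot C=1$ and $C^2=-1$ passes through $P$.
\end{lemma}

\begin{proof}
Put $c=4$ if $m=7$, and $c=2$ if $m=4$. Then $h^0(cK)>4$, so some $E\in|cK|$ contains $Z$. Also $H^1((m-c)K)=0$. By Theorem~\ref{cfhr} it suffices to show that $(m-1)d-B^2>\deg(Z\cap B)$ for $0<B\leq E$, where $d=K\cdot B$. Note that $B^2\leq d^2/K^2\leq cd$.

For $m=7$, the left side is at least $6d-d^2\geq5$ if $d\leq2$, and at least $2d\geq6$ if $d\geq3$. For $m=4$, it is at least $d$ if $d\geq5$, and at least $3d-d^2/4\geq5$ if $2\leq d\leq4$. If $m=4$ and $d=1$, then $B^2$ is odd and negative. So the left side is at least $6$, unless $B^2=-1$, in which case it equals $4$ and $B$ misses $Z$.
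\end{proof}

\begin{lemma}\label{through-P}
In case (A), every invariant curve $C$ through $P$ satisfies $\gamma(C)\geq p-3$.
\end{lemma}

\begin{proof}
Suppose that $p_a(C)<(p-1)/2$, and let $\rho\colon\tilde C\to X$ be the normalization of $C$. By Lemma~\ref{local}, the vector field $\partial$ is regular on $\tilde C$ and vanishes over $P$. For $g\in\cO_1$, the function $\rho^*g$ is killed by $\partial$, so $\rho^*g=h^p$ for some $h$. Put $\delta_C(g)=(\partial h)^p$.

Locally lift $\exp(\epsilon\partial)$ to a homomorphism $e'$ modulo $\epsilon^{p+1}$, as in the proof of Proposition~\ref{D1}. Then $e'(\rho^*g)=\rho^*g+\epsilon^p\delta_C(g)$ for $g\in\cO_1$. The homomorphisms $\rho^*e_U$ and $e'\rho^*$ agree modulo $\epsilon^p$, so they differ by $\epsilon^p$ times a local section of $\rho^*T_X$. Thus $\rho^*\delta_U-\delta_C$ is induced by a local section of $\rho^*N$.

In~(\ref{glue}) the $n_U$ are regular sections of $N$, since $\lambda=1$. So $\rho^*D_1-\delta_C$ is locally induced by sections of $\rho^*N$. These sections glue, because they are determined by their action on $\cO_1$ at the general point of $C$. The resulting global section is nonzero: over $P$, the function $\delta_C(xy)$ vanishes and $D_1(xy)$ does not. But $\deg\rho^*N=-(K+\Delta)\cdot C<0$, a contradiction.
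\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult-thm}]
We trivialize $K$ near $P$ by $dx\wedge dy$, which corresponds to the section $a\,d(xy)$ of $L$ and is killed by $D$.

\textbf{Case (B).} Here $dx\wedge dy$ is also killed by $D_1$. So near $P$ the operator $(1-D_1^{p-1})(1-D^{p-1})$ on $H^0(7K)$ is the projection to degree zero. Apply it to sections that restrict to $1$ and to $xy$ on $Z$, which exist by Lemma~\ref{jets}. Since $1$ and $xy$ have degree zero, we get two independent sections killed by $D$ and $D_1$. Corollary~\ref{two-sections} gives $p(p-3)\leq56K^2$. As $p\geq11$, this implies both inequalities.

\textbf{Case (A).} The sections of $2K$ that vanish at $P$ form a nonzero $D$-stable space. Take an eigenvector of $D$ in it, and a component $C$ of its divisor through $P$. If the multiplicity of $C$ is divisible by $p$, then $p\leq2K^2$. Otherwise $C$ is invariant, and Lemma~\ref{through-P} gives $p-3\leq\gamma(C)\leq6K^2$. This proves that
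\begin{equation}\label{linear}
p\leq6K^2+3 .
\end{equation}

Now suppose that $p^2\geq484K^2$. Together with~(\ref{linear}) this gives $p>77$. Hence $K^2\geq4$ and $p(p-3)>462K^2$.

A curve of negative square through $P$ is invariant, since its normal bundle has no sections. By Lemma~\ref{through-P} it cannot have $\gamma=0$. So Lemma~\ref{jets} applies with $m=4$, and $H^0(4K)^D$ maps onto $\cO_Z^D=\langle1,xy\rangle$. This space of sections is spanned by eigenvectors of $D_1$. No eigenvector restricts to a nonzero multiple of $xy$, because $D_1$ of such a section does not vanish at $P$. Hence there are eigenvectors $s,t\in H^0(4K)^D$ which do not vanish at $P$ and have independent restrictions to $Z$. The function $g=t/s\in F_1$ is a unit at $P$ and is not a $p$-th power.

\textbf{Claim.} For every $s'\in H^0(12K)^D$, the function $g'=s'/s^3$ is algebraic over $k(g)$.

We may assume that $s'$ is an eigenvector of $D_1$. We compare logarithmic forms, as in the method of Darboux and Jouanolou~\cite{Jo78}. The forms $dg/g$ and $dg'/g'$ are rational sections of $L$ killed by $D$ and $D_1$. As $2$-forms, their polar divisors are at most $\dv(sts')_{\mathrm{red}}+\Delta$. Since $Ds=0$, the order of $s$ along each component of $\Delta$ is congruent to $-4$ modulo $p$, and so it is at least $2$. Therefore $sts'\,dg/g$ and $sts'\,dg'/g'$ lie in $H^0(21K)^D$, in the same eigenspace of $D_1$. As $21\cdot22=462$, Corollary~\ref{two-sections} gives $dg'/g'=c\,dg/g$ with $c\in k$.

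Applying the Cartier operator shows that $c\in\Fp$. Representing $c$ by an integer, we get $g'=g^ch^p$ with $h\in F$ regular at $P$. Since $h^p$ is an eigenvector of $D_1$, we have $Dh=\mu h$ with $\mu\in\Fp$.

Suppose that $\mu\neq0$. Then $h(P)=0$. Let $C$ be a component of $\dv(h)$ through $P$, of multiplicity $e$. Then $peC\leq\dv(s')$, so $pe\,K\cdot C\leq12K^2$. In particular $e<p$, and $C$ is invariant. But
\[
\gamma(C)\leq144K^2/p^2+12K^2/p<1+p/40<p-3,
\]
contrary to Lemma~\ref{through-P}. Hence $h\in F_1$.

Thus $g'$ lies in the field $F_1^p(g)$, which has index at least $p^2$ in $F$. If $g$ and $g'$ were algebraically independent, we would get
\[
p^2\leq[F:k(g,g')]\leq(g)_\infty\cdot(g')_\infty\leq48K^2,
\]
which is false. This proves the claim.

Let $k(B)$ be the algebraic closure of $k(g)$ in $F$. It is separable over $k(g)$, since $g\notin F^p$, and so $k(B)\subset F_1$. Let $C$ be a general fiber of $X\dashrightarrow B$. It is an invariant curve, and a component of multiplicity one of a member $E\in|4K|$ of the pencil spanned by $s$ and $t$. By the claim, the restriction of $H^0(12K)^D$ to $C$ has rank at most one. We show that its rank is at least two.

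Put $d=K\cdot C$. Proposition~\ref{pencil} and~(\ref{linear}) give $p-3\leq d+6d^2/(p-3)$. Hence $d\geq(p-3)/3$, and so $7d>2p$.

Since $H^1(8K)=0$ and $D$ is semisimple, $H^0(12K)^D\to H^0(\cO_E(12K))^D$ is surjective. The sheaf $\cO_E(12K)$ has the $D$-stable subsheaf
\[
\mathcal{A}=\cO_C(12K-E+C)\cong\omega_C(7K),
\]
whose sections restrict injectively to $C$. By Serre duality, $H^0(\mathcal{A})^D$ is dual to $H^1(\mathcal{F})$, where $\mathcal{F}=(\omega_C\otimes\mathcal{A}^{-1})^D$ is a torsion free sheaf of rank one on $\pi(C)$. Let $\mathcal{F}'$ be the line bundle generated by $\mathcal{F}$ on the normalization of $\pi(C)$. Its pullback to $\tilde C$, under a map of degree $p$, maps nontrivially to $\cO_{\tilde C}(-7K)$. So $\deg\mathcal{F}'\leq-7d/p<-2$, and
\[
h^1(\mathcal{F})\geq h^1(\mathcal{F}')\geq-\deg\mathcal{F}'-1\geq2 .
\]
This contradiction shows that $p^2<484K^2$.
\end{proof}

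\section{Examples.}\label{examples}

In this section $p\geq3$, and we prove Theorem~\ref{sharp}. Base change by Frobenius is a known way to produce vector fields on surfaces with rational double points; see for instance~\cite{ST26}. We follow it by a second inseparable cover, which removes the singularities.

Let $E$ be an ordinary elliptic curve, and let $S\to E$ be a smooth projective family of connected curves. Let $B=\sum B_i$ be a sum of sections with simple normal crossings. Let $a_i$ be integers prime to $p$, such that $p\nmid a_i+a_j$ whenever $i\neq j$ and $B_i$ meets $B_j$. Suppose that there is $\psi\in k(S)$ whose divisor is congruent modulo $p$ to $\sum a_iB_i$ plus a combination of fibers. Let $\tilde S$ be the blow up of the nodes of $B$, let $G$ be the sum of the exceptional curves, and let $\tilde B$ be the strict transform of $B$.

\begin{proposition}\label{construction}
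There are a smooth projective surface $X$, a nonzero vector field $D$ on $X$ with $D^p=D$, and a finite purely inseparable morphism $\rho\colon X\to\tilde S$ of degree $p^2$, such that
\[
K_X\equiv\rho^*\Big(K_{\tilde S}+\big(1-\tfrac1p\big)\tilde B\Big),\qquad K_X^2=p^2(K_{\tilde S}+\tilde B)^2+\tilde B^2 .
\]
\end{proposition}

\begin{proof}
Let $E'\to E$ be the purely inseparable cover of degree $p$, and put $Y=\tilde S\times_EE'$. Let $w$ be a local parameter on $E'$, so that $w^p$ is one on $E$. The fibers of $\tilde S\to E$ are reduced and nodal. So $Y$ is smooth except over their nodes, where it has the form $uv=w^p$. Relative dualizing sheaves commute with base change, and $K_E$ and $K_{E'}$ are trivial. Hence $K_Y$ is the pullback of $K_{\tilde S}$.

Since $E'$ is ordinary, it has a nowhere vanishing regular form $dt/t$, where $\dv(t)$ is divisible by $p$. The dual vector field lifts to a regular vector field $\partial$ on $Y$ that kills $k(\tilde S)$. Thus $\partial(t\psi)=t\psi$, and $t\psi$ is not a $p$-th power. Let $X$ be the normalization of $Y$ in $k(Y)(z)$, where $z^p=t\psi$. Let $D$ be the derivation over $k(Y)$ with $Dz=z$.

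The fibers of $S\to E$ pull back to $Y$ as multiples of $p$. So locally on $Y$, and up to a $p$-th power, $t\psi$ has one of the following forms, where $\varepsilon$ is a unit.
\begin{enumerate}
\item At a smooth point not over $\tilde B$ it is $\varepsilon$. Since $\partial\varepsilon=\varepsilon$, the form $d\varepsilon$ does not vanish. So $X$ is smooth, and $D$ is regular and nonvanishing.
\item At a point over $\tilde B_i=\{\beta=0\}$ it is $\varepsilon\beta^{a_i}$. After multiplying $\beta$ by a unit, $X$ is given by $x^p=\beta$. So $X$ is smooth, and $D=a_ix\,\partial/\partial x$.
\item At a node, lying on the exceptional curve $\{u=0\}$ over a point of $B_i\cap B_j$, it is $\varepsilon u^{a_i+a_j}$. After multiplying $u$ and $v$ by inverse units, $X$ is given by $x^p=u$, $y^p=v$, $xy=w$. So $X$ is smooth, and $D=(a_i+a_j)(x\,\partial/\partial x-y\,\partial/\partial y)$.
\end{enumerate}
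Thus $D$ is a global vector field with quotient $Y$, and its divisorial part $\Delta$ satisfies $p\Delta=\rho^*\tilde B$. The canonical bundle formula of Section~\ref{prelim} gives the formula for $K_X$. The components of $\tilde B$ are disjoint elliptic curves, so $(K_{\tilde S}+\tilde B)\cdot\tilde B_i=0$. This gives the formula for $K_X^2$.
\end{proof}

Put $A=K_{\tilde S}+(1-1/p)\tilde B$. Its degree is $1-2/p>0$ on each exceptional curve, and $-\tilde B_i^2/p$ on $\tilde B_i$. By Nakai's criterion, $A$ and $K_X$ are therefore ample under the following three conditions: $B$ is ample, every $\tilde B_i^2$ is negative, and $A$ is numerically equivalent to an effective $\mathbb{Q}$-divisor with support $\tilde B+G$.

\begin{example}
Let $S=E\times E$, with the first projection. Fix $c\in E\setminus\{0\}$. Let $B_1,B_2,B_3$ be the graphs of $\xi\mapsto\xi$, $\xi\mapsto c-\xi$ and $\xi\mapsto0$, and take $(a_1,a_2,a_3)=(1,1,-2)$. On the generic fiber, $\sum a_iB_i$ is linearly equivalent to $(c)-(0)$. This class is divisible by $p$, so $\psi$ exists.

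The sections meet transversally in $4+1+1=6$ distinct points. Thus $B^2=12$, and $B$ is ample. The $\tilde B_i$ have squares $-5,-5,-2$, and $K_{\tilde S}=G$. So the three conditions hold. We have $(K_{\tilde S}+\tilde B)^2=12-6=6$, and hence
\[
K_X^2=6p^2-12 .
\]
The surface $X$ dominates an abelian surface, so it is not uniruled. Its \'etale fundamental group is that of $E\times E$, because $\rho$ is purely inseparable. This proves Theorem~\ref{sharp}(1).
\end{example}

\begin{example}
Let $p\geq5$ and $S=E\times\mathbb{P}^1$. Let $B_1,B_2,B_3$ be the constant sections $0,1,\infty$. Let $B_4$ be the graph of a map $E\to\mathbb{P}^1$ of degree two that is unramified over these three points. Take $(a_1,\dots,a_4)=(1,1,1,-3)$. The function $\psi$ exists because $\sum a_i=0$.

The divisor $B$ is ample and has six nodes, and $\tilde B_i^2=-2$ for all $i$. Moreover
\[
A\equiv\big(\tfrac13-\tfrac1p\big)(\tilde B_1+\tilde B_2+\tilde B_3)+\big(1-\tfrac1p\big)\tilde B_4+\tfrac13G ,
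\]
so $K_X$ is ample. Finally $(K_{\tilde S}+\tilde B)^2=(K_S+B)^2-6=2$, and hence
\[
K_X^2=2p^2-8 .
\]
This proves Theorem~\ref{sharp}(2).
\end{example}

\end{document}
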